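\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{Remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cU}{\mathcal U}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\bH}{\mathbf H}
\newcommand{\sF}{\mathsf F}
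\newcommand{\HT}{\pi_{\rm HT}}
\newcommand{\Sh}{{\rm Sh}}
\newcommand{\Fl}{{\rm Fl}}
\newcommand{\Bun}{{\rm Bun}}
\newcommand{\Fr}{{\rm Fr}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Spd}{Spd}

\title[Special points and zeta functions]{Special points and the zeta functions\\ of compact Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the action of the local Weil group on the Jacquet module of the cohomology of a compact Shimura variety by counting special points in characteristic zero. When the adjoint group has no absolutely simple factor we deduce: (1) for data of abelian type, an automorphic formula for the semisimple zeta function at Iwahori level, at every prime where the group is quasi-split, however ramified; (2) for adjoint data of any type, including $E_6$ and $E_7$, Kottwitz's formula for the trace of Frobenius at almost all places of degree one. The latter determines the Galois action on the cohomology up to semisimplification. For the $27$-dimensional varieties of type $E_7$ we obtain all but finitely many factors of the Hasse-Weil zeta function.
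\end{abstract}

\maketitle
\tableofcontents

\section{Main results}\label{main_sec}

Let $(G,X)$ be a Shimura datum with reflex field $E$, Hodge class $\{\mu\}$ and dimension $d$. We assume that $G_{\rm ad}$ is anisotropic over $\Q$, so that the varieties $\Sh_K$ are projective, and that the center of $G$ has the same split rank over $\Q$ and over $\R$. Let $p$ be a prime at which $G$ is quasi-split, and let $B=TU$ be a Borel subgroup over $\Qp$, with modulus $\delta$ and relative Weyl group $W_0$. Wild ramification and $p=2$ are allowed. Fix a place $v\mid p$ of $E$, with Weil group $\cW_v$, and for $\ell\neq p$ put
$$
\bH^i=\varinjlim_K H^i(\Sh_{K,\bar E},\Ql),\qquad \bH^*=\sum_i(-1)^i\,\bH^i .
$$

Langlands and Kottwitz \cite{K90} predicted how $\cW_v$ acts on $\bH^*$. Their method needs a description of the points modulo $p$, a test function, and a twisted fundamental lemma for that function. For parahoric level the test function was made explicit by Haines \cite[\S8]{H18} and identified with the trace on nearby cycles by Haines and Richarz \cite{HR}. The first ingredient is the obstacle for varieties unrelated to abelian varieties, and the third is an obstacle for ramified groups. We avoid both by computing the normalized Jacquet module $\Jac\bH^*$ on the generic fiber.

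Let $\Lambda_\mu\subset X_*(T)$ be the set of cocharacters in $\{\mu\}$. It is the set of weights of the minuscule representation $V_\mu$ of $\widehat G\rtimes\cW_E$. If $\lambda\in\Lambda_\mu$ has field of definition $E_\lambda\supset E_v$, class field theory gives
$$
r_\lambda:\ \cW_{E_\lambda}\longrightarrow E_\lambda^\times\overset{\lambda}{\longrightarrow}T(E_\lambda)\overset{\rm Nm}{\longrightarrow}T(\Qp).
$$
Let $T_\epsilon$ be the set of $t\in T(\Qp)$ with $|\alpha(t)|<\epsilon$ for all positive roots $\alpha$. For $\epsilon=1$ we call these elements {\em contracting}. A {\em special pair of type $\lambda$} is a pair $(\gamma,h)\in G(\Q)\times X$ with $\gamma h=h$ such that, for some $g\in G(\Qp)$, the element $\gamma_p=g^{-1}\gamma g$ is contracting and $g^{-1}\mu_hg=\lambda$. Both $\gamma_p$ and $\lambda$ are determined by the pair. For $f^p\in C_c^\infty(G(\A_f^p))$, and $\phi\in C^\infty_c(T(\Qp))$ supported on contracting elements, set
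$$
N_\lambda(\phi,f^p)=\sum_{(\gamma,h)}\vol\big(G_\gamma(\Q)\backslash G_\gamma(\A_f)\big)\;\delta^{1/2}(\gamma_p)\,\phi(\gamma_p)\;O_\gamma(f^p),
$$
the sum being over the $G(\Q)$-conjugacy classes of special pairs of type $\lambda$.

For $\tau\in\cW_v$ let $\|\tau\|$ be the scalar by which $\tau$ acts on $\Q_\ell(-1)$. We call $\tau$ {\em ordinary} if every $\lambda\in\Lambda_\mu$ fixed by $\tau$ is $W_0$-conjugate to the dominant element $\mu$ of $\Lambda_\mu$. If $G_{\Qp}$ is unramified and $E_v=\Qp$, every Frobenius element is ordinary. If $W_0$ is transitive on $\Lambda_\mu$, every $\tau$ is ordinary.

\begin{thmx}\label{thm_A}
\textup{(1)} For each $\lambda\in\Lambda_\mu$ there is a unique virtual admissible representation $A_\lambda$ of $T(\Qp)\times G(\A_f^p)$ such that $\tr(\phi\times f^p\,|\,A_\lambda)=N_\lambda(\phi,f^p)$ whenever $\phi$ is supported on $T_\epsilon$, with $\epsilon$ small in terms of the levels of $\phi$ and $f^p$.

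\textup{(2)} Let $\tau\in\cW_v$ with $\|\tau\|\geq1$, and assume one of the following.
\begin{enumerate}
\item[(a)] $(G,X)$ is of abelian type.
\item[(b)] $\tau$ is ordinary, $f^p$ is bi-invariant under the prime-to-$p$ part of a compact open subgroup $K\subset G(\A_f)$, and $p$ lies outside a finite set depending only on $(G,X,K)$.
\end{enumerate}
Then for all $\phi\in C_c^\infty(T(\Qp))$,
\begin{equation}\label{A_eq}
\tr(\tau\times\phi\times f^p\,|\,\Jac\bH^*)=\|\tau\|^{d/2}\sum_{\lambda\in\Lambda_\mu,\ \tau\lambda=\lambda}\tr\big(r_\lambda(\tau)\,\phi\times f^p\,\big|\,A_\lambda\big).
\end{equation}
\end{thmx}

To pass to automorphic forms we impose the condition
\begin{equation}\tag{$*$}
\mbox{no $\Q$-simple factor of $G_{\rm ad}$ is absolutely simple.}
\end{equation}
It is automatic for factors of type $E_6$ or $E_7$: by Tits' tables and Harder's Hasse principle, an absolutely simple such factor would be isotropic. Let $H$ run over the elliptic endoscopic data of $G$, with semisimple element $s$. Under $(*)$, the stable trace formula of $H$, with Kottwitz's function at infinity, is the character of a virtual representation $\Pi_H=\sum a_H(\pi)\,\pi$ of $H(\A_f)$. It is built from the discrete automorphic spectra of $H$ and its iterated endoscopic groups (Lemma \ref{spectral_lem}). When $\Jac\pi_p\neq0$, let $\psi_{\pi_p}$ be the parameter of the cuspidal support of $\pi_p$, viewed in ${}^LG$. We write $f^{p,H}$ for the endoscopic transfer of $f^p$, and $\phi^H$ for the explicit transfer of $\phi$ defined in \S\ref{transfer_sec}.

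\begin{thmx}\label{thm_B}
Assume $(*)$ and the hypotheses of Theorem \ref{thm_A}\textup{(2)}. Then both sides of \textup{(\ref{A_eq})} are equal to
$$
\|\tau\|^{d/2}\sum_H\iota(G,H)\sum_\pi a_H(\pi)\,\tr\pi^p(f^{p,H})\,\tr(\phi^H\,|\,\Jac\pi_p)\,\tr\big(s\,\psi_{\pi_p}(\tau)\,\big|\,V_\mu\big).
$$
\end{thmx}

The first application is to bad reduction. For an eigenvalue $z$ of $s$ on $V_\mu$, let $V_z$ be the eigenspace, and let $L_v(u,\pi,V_z)$ be the Euler factor of the representation of $\cW_v$ on $V_z$ through $\psi_{\pi_p}$. Complex powers of Euler factors are defined by their logarithms. We write $e_J$ for the idempotent of a compact open subgroup $J$.

\begin{thmx}\label{thm_C}
Let $(G,X)$ be of abelian type and satisfy $(*)$. Let $K=K^pK_p$ be neat, where $K_p$ is the Iwahori subgroup of an alcove in the apartment of $T$, or its pro-$p$ radical. Then the semisimple local zeta function is
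$$
\zeta_v^{\rm ss}(u,\Sh_K)=\prod_{H,\,\pi,\,z}L_v\big(u-\tfrac d2,\pi,V_z\big)^{z\,n_H(\pi)},
$$
where $n_H(\pi)=\iota(G,H)\,a_H(\pi)\,\tr\pi^p(e_{K^p}^H)\,\tr(e^H_{K_p\cap T}\,|\,\Jac\pi_p)$.
\end{thmx}

This is the kind of formula for which the Test Function Conjecture \cite{H14} was designed. Such formulas are known for various unitary Shimura varieties whose group at $p$ is built from general linear groups and their inner forms, and there even for deeper level \cite{H05,SS,CH}. Haines, Zhou and Zhu have announced work on parahoric level by the Langlands-Kottwitz method.

The second application makes no assumption on the type of $(G,X)$.

\begin{thmx}\label{thm_D}
Let $G$ be adjoint and satisfy $(*)$, and let $K$ be neat. For all but finitely many $v$, all ordinary $\tau\in\cW_v$ with $\|\tau\|\geq 1$, and all $K$-bi-invariant $f=f^pe_{K_p}$,
$$
\tr(\tau\times f\,|\,\bH^*)=\|\tau\|^{d/2}\sum_H\iota(G,H)\sum_\pi a_H(\pi)\,\tr\pi(f^H)\,\tr\big(s\,\psi_{\pi_p}(\tau)\,\big|\,V_\mu\big).
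$$
These identities determine the semisimplification of each $H^i(\Sh_{K,\bar E},\Ql)$ as a Galois and Hecke module. If $G$ is of type $E_7$ and $d=27$, then up to finitely many Euler factors
$$
\zeta(u,\Sh_K)=\prod_{H,\,\pi,\,z}L\big(u-\tfrac{27}2,\pi,V_z\big)^{z\,\iota(G,H)\,a_H(\pi)\tr\pi(e_K^H)}.
$$
\end{thmx}

For abelian type, the trace of Frobenius at good primes was computed by Kottwitz \cite{K92} and by Kisin, Shin and Zhu \cite{KSZ}. Beyond abelian type, integral models at large primes are due to Bakker, Shankar and Tsimerman \cite{BST} and to Madapusi and Youcis \cite{MY}. A point count on these models by Lee and Madapusi is announced in \cite{MY}. To our knowledge no formula for the trace of Frobenius on the exceptional varieties has appeared.

The method has limits. We do not treat non-compact varieties, or non-ordinary $\tau$ outside abelian type. We also do not obtain every parahoric level, since the Jacquet module need not determine the invariants under a larger parahoric subgroup; this happens already for ${\rm SL}_2$.

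\smallskip

The paper is arranged as follows. In \S\ref{cells_sec} we filter $\Jac\bH^*$ by the Bruhat cells of the Hodge-Tate flag variety, and show that the cell of $\lambda$ contributes $A_\lambda$. In \S\ref{weil_sec} we give a criterion for the Weil group to act on this contribution through $r_\lambda$, and verify it for abelian type using the Igusa stacks of \cite{DHKZ}. In \S\ref{ord_sec} we verify it for the $\mu$-ordinary cells of an arbitrary datum using \cite{MY}, which completes the proof of Theorem \ref{thm_A}. Theorem \ref{thm_B} is proved in \S\ref{stab_sec}, and Theorems \ref{thm_C} and \ref{thm_D} in \S\ref{zeta_sec}.

\section{General notation}\label{notation_sec}

Let $C$ be the completion of $\overline{\Q}_p$ and $k$ its residue field. We fix an embedding $\overline\Q\to C$ inducing $v$, and an isomorphism $\Ql\cong\mathbb C$. The reciprocity map sends uniformizers to arithmetic Frobenius elements, and $\psi_\chi$ denotes the parameter of a character $\chi$ of a torus in this normalization. (With the opposite normalization, $V_\mu$ is replaced by $V_{-\mu}$.) For a smooth representation $\pi$ we put $\Jac\pi=\delta^{-1/2}\otimes\pi_{U(\Qp)}$.

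For a cocharacter $\lambda$, let $P_\lambda$ be the parabolic subgroup on whose Lie algebra $\lambda$ has weights $\geq0$, and $N_\lambda^-$ the unipotent radical of its opposite. Let $\Fl$ be the variety of conjugates of $P_\mu$. Its $T$-fixed points are the points $x_\lambda=P_\lambda$ for $\lambda\in\Lambda_\mu$. We have the open chart $\cU_\lambda=N_\lambda^-x_\lambda$ and the Bruhat cell $C_\lambda=Ux_\lambda\subset\cU_\lambda$, of dimension $n_\lambda$. With $\rho$ the half sum of the positive roots,
\begin{equation}\label{dim_eq}
n_\lambda=\tfrac d2-\langle\rho,\lambda\rangle,\qquad \delta^{1/2}(r_\lambda(\tau))=\|\tau\|^{\langle\rho,\lambda\rangle}.
\end{equation}
We use the same symbol for a variety over $C$, its adic space, and its diamond.

We may shrink $K^p$, and we take it inside a principal congruence subgroup of level at least $3$. Let $\cX=\varprojlim_{K_p}\Sh_{K^pK_p,C}$. We let $G(\Qp)$ act on the left, by $g\cdot[h,y]=[h,yg^{-1}]$. Compact subgroups act freely. The groups $G(\Qp)$ and $\cW_v$ act on cohomology by transport of structure.

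For every Shimura datum the $p$-adic local systems are de Rham \cite{LZ}, and their Hodge-Tate filtrations define a proper map
$$
\HT:\cX\longrightarrow\Fl ,
$$
equivariant for $G(\Qp)\times\cW_v$ and invariant under the Hecke operators away from $p$ (see \cite[\S4.4]{BP}). For a special point $x=[h,y]$ put $\lambda_x=y_p^{-1}\mu_hy_p$. The reciprocity law \cite[\S12]{Mil} gives the Galois action on the fibers of the local systems at $x$, and hence their Hodge-Tate decomposition. The result is
\begin{equation}\label{special_eq}
\HT(x)=P_{\lambda_x},\qquad\quad \tau x=r_\lambda(\tau)\cdot x\quad\mbox{if $\lambda_x=\lambda\in\Lambda_\mu$ and $\tau\in\cW_{E_\lambda}$.}
\end{equation}

\section{Bruhat cells and special points}\label{cells_sec}

In this section $(G,X)$ is of any type and $p$ is any quasi-split prime.

\subsection{Attracting neighborhoods}

Let $O\subset\Fl$ be a $B$-stable Zariski open subset. Let $Z_O$ be the union of the opposite cells $U^-x_\lambda$ with $x_\lambda\in O$. It is closed, because the opposite cells satisfy the reversed closure relations. A $T$-stable open set containing $x_\lambda$ contains $\cU_\lambda$. Hence $O$ is the union of the $\cU_\lambda$ with $x_\lambda\in O$, and $Z_O\subset O$.

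\begin{lemma}\label{attract_lem}
Let $\Omega$ be a quasi-compact open subset of the adic space $O$, and $\Omega'$ an open neighborhood of $Z_O$. If $\epsilon$ is small, then $t\Omega\subset\Omega'$ for all $t\in T_\epsilon$.
\end{lemma}

\begin{proof}
Cover $\Omega$ by bounded subsets of the charts $\cU_\lambda\subset O$. A point of such a subset has the form $uu^-x_\lambda$, with $u^-\in U^-$ and $u$ in a bounded subset of $U$. Its image under $t$ is $(tut^{-1})z$ with $z\in Z_O$. Now $tut^{-1}\to1$ uniformly as $\epsilon\to0$, and $Z_O$ is proper.
\end{proof}

For each of the finitely many $O$, choose quasi-compact open sets $Z_O\subset\Omega'\subset\Omega\subset O$ such that $\Omega$ contains the closure of $\Omega'$. Choose an open pro-$p$ subgroup $K_0=U_0T_0U_0^-$, with Iwahori factorization, which stabilizes all of them. It may be taken arbitrarily small. Then choose $\epsilon\le 1$ such that all $t\in T_\epsilon$ satisfy
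$$
t\Omega\subset\Omega',\qquad tU_0t^{-1}\subset U_0,\qquad t^{-1}U_0^-t\subset U_0^- .
$$
For such $t$, conjugation is a bijection
\begin{equation}\label{conj_eq}
K_0/T_0\times tT_0\overset{\sim}{\longrightarrow}K_0tK_0 .
\end{equation}
Indeed, contracting elements are strongly regular and no two of them are conjugate, so the map is injective. Its Jacobian is $\delta(t)^{-1}=[K_0tK_0:K_0]$, so its compact image has full measure.

Put $\cX_\Omega=\HT^{-1}(\Omega)/K_0$, a quasi-compact open subset of $\Sh_{K^pK_0,C}$. The groups $H^i_c(\cX_\Omega,\Z/\ell^m)$ are finite, and their limit is finitely generated over $\Z_\ell$ \cite{Hub}. The semigroup $K_0T_\epsilon K_0$ maps $\Omega$ into itself. So the operators $u_t=e_{K_0}te_{K_0}$, for $t\in T_\epsilon$, act on these groups, and $u_tu_{t'}=u_{tt'}$.

\subsection{The contribution of a cell}

For $\Sigma$ one of the sets $O$ or $C_\lambda$, define
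$$
M_m^i(\Sigma)=\big(H^i_c(\HT^{-1}\Sigma,\Z/\ell^m)_{U(\Qp)}\big)^{T_0},\qquad M^i(\Sigma)=\big(\varprojlim_mM^i_m(\Sigma)\big)\otimes\Ql .
$$
These are modules over $T(\Qp)/T_0$ and over the Hecke algebra of $K^p$.

\begin{lemma}\label{unit_lem}
The group $M^i_m(O)$ is the localization of $H^i_c(\cX_\Omega,\Z/\ell^m)$ at $u_t$, for any $t\in T_\epsilon$, and $t$ acts on it as $u_t$. Hence it is finite, and $M^i(O)$ is the summand of $H^i_c(\cX_\Omega,\Ql)$ on which the eigenvalues of the $u_t$ are $\ell$-adic units.
\end{lemma}

\begin{proof}
Let $M=H^i_c(\HT^{-1}\Omega,\Z/\ell^m)$, a smooth $K_0$-module with $M^{K_0}=H^i_c(\cX_\Omega,\Z/\ell^m)$. By Lemma \ref{attract_lem} the sets $t^{-n}\Omega$ exhaust $O$, and the groups $t^{-n}U_0t^n$ exhaust $U(\Qp)$. So $M^i_m(O)$ is the localization of $(M_{U_0})^{T_0}\cong M^{U_0T_0}$ at $e_{U_0}t$. This operator restricts to $u_t$ on $M^{K_0}$. If $w\in M^{U_0T_0}$, then $t^nw$ is fixed by $T_0U_0^-$ for large $n$, so $e_{U_0}t^nw\in M^{K_0}$. Thus the two localizations agree.
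\end{proof}

The functors of $U(\Qp)$-coinvariants and $T_0$-invariants are exact. So if $O'=O\sqcup C_\lambda$, there is a long exact sequence
\begin{equation}\label{les_eq}
\cdots\to M^i_m(O)\to M^i_m(O')\to M^i_m(C_\lambda)\to\cdots .
\end{equation}
Its terms are finite, so it stays exact in the limit over $m$.

\subsection{Counting fixed points}

Let $\phi_t$ be the characteristic function of $tT_0$ divided by $\vol(T_0)$.

\begin{prop}\label{lef_prop}
For $t\in T_\epsilon$ and $f^p$ of level $K^p$,
$$
\tr\big(u_t\times f^p\,\big|\,H^*_c(\cX_\Omega,\Ql)\big)=\delta^{1/2}(t)\sum_{x_\lambda\in O}N_\lambda(\phi_t,f^p).
$$
\end{prop}

\begin{proof}
We may take $f^p=1_{K^pg^pK^p}/\vol(K^p)$. Put $J=K^pK_0$ and $g=g^pt$. The operator $\delta(t)^{-1}u_t\times f^p$ is induced by the part $\Gamma\to\cX_\Omega\times\cX_\Omega$ of the Hecke correspondence of $JgJ$ whose source lies in $\cX_\Omega$. The source map of $\Gamma$ is finite \'etale. The target map lands in $\cX_{\Omega'}$, whose closure lies in $\cX_\Omega$. So $\Gamma$ carries the boundary of $\cX_\Omega$ into a closed set disjoint from that boundary. In this situation Mieda's Lefschetz formula \cite[\S2.2, Thm.\,3.13]{Mie} says that the trace is the number of fixed points of $\Gamma$, counted with their usual multiplicities.

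Over $\mathbb C$, a fixed point of the Hecke correspondence is given by a point $[h,y]$ and an element $\gamma\in G(\Q)$ with $\gamma h=h$ and $y^{-1}\gamma y\in JgJ$. By (\ref{conj_eq}) we can choose $y$ so that $y_p^{-1}\gamma y_p\in tT_0$. Thus $\gamma$ is strongly regular, the fixed point has multiplicity one, and $h$ factors through the torus $G_\gamma$. So $(\gamma,h)$ is a special pair, of type $\lambda=y_p^{-1}\mu_hy_p$. By (\ref{special_eq}) the fixed point lies on $\Gamma$ exactly when $x_\lambda\in\Omega$, that is, when $x_\lambda\in O$.

The stabilizer of $(\gamma,h)$ in $G(\Q)$ is $G_\gamma(\Q)$, which is discrete in $G_\gamma(\A_f)$ by our assumption on the center. Hence the class of $(\gamma,h)$ accounts for
$$
\vol\big(G_\gamma(\Q)\backslash G_\gamma(\A_f)\big)\,O_\gamma(1_{JgJ})/\vol(J)
$$
fixed points. By (\ref{conj_eq}), $O_\gamma(1_{JgJ})/\vol(J)=O_\gamma(f^p)\,\phi_t(\gamma_p)$. Multiplying by $\delta(t)$ gives the formula.
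\end{proof}

\begin{cor}\label{A1_cor}
Theorem \ref{thm_A}\textup{(1)} holds. For all $\ell$ outside a finite set depending on $K^pK_0$,
$$
\delta^{-1/2}\otimes M^*(C_\lambda)=A_\lambda^{T_0K^p},\qquad \delta^{-1/2}\otimes M^i(\Fl)=(\Jac\bH^i)^{T_0K^p}.
$$
\end{cor}

\begin{proof}
Write $C_\lambda=O'\setminus O$. Take the difference of the two corresponding virtual modules $H^*_c(\cX_\Omega,\Ql)$, discard the part on which the $u_t$ are nilpotent, and twist by $\delta^{-1/2}$. This gives a finite-dimensional virtual module with character $N_\lambda$ on $T_\epsilon$. The semigroup $T_\epsilon$ generates $T(\Qp)$, so such a module is unique by linear independence of characters. It is therefore independent of $\ell$ and compatible with changes of level. This defines $A_\lambda$.

The Lefschetz numbers are rational, so the finitely many characters of $T(\Qp)/T_0$ occurring in $A_\lambda^{T_0K^p}$ take algebraic values. By comparison with Betti cohomology, the characters occurring in $(\Jac\bH^i)^{T_0K^p}$ are also algebraic and independent of $\ell$. The group $T(\Qp)/T_0$ is finitely generated, so for almost all $\ell$ all these values are units at every place above $\ell$. Now apply Lemma \ref{unit_lem} and (\ref{les_eq}).
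\end{proof}

\begin{Remark}
Boxer and Pilloni \cite{BP} filter coherent cohomology by the same cells. Lefschetz formulas on the flag variety are used in \cite{HKW} for elliptic elements. Testing against contracting elements goes back to Deligne and Casselman \cite{Cas}, and to the elementary functions of Labesse \cite{L90}.
\end{Remark}

\section{The action of the Weil group on a cell}\label{weil_sec}

\subsection{A descent criterion}

We use the stacks of bundles on the Fargues-Fontaine curve \cite{FS}, taken over $\Spd k$. Let $\Fr$ denote absolute Frobenius, which acts trivially on \'etale cohomology. For $\tau\in\cW_v$ let $\tilde\tau$ be the composite of $\tau$ with the power of $\Fr$ that makes it $k$-linear. It acts on $\Spd C$, $\Fl$ and $\cX$. The quotient of $\Spd C$ by this action of $\cW_v$ is ${\rm Div}^1$.

The variety $\Fl$ is a minuscule Schubert cell in the $B_{\rm dR}^+$-Grassmannian, the point $x_\lambda$ being $\lambda(\xi)^{-1}$ for a uniformizer $\xi$ of $B_{\rm dR}^+$. Modifying the trivial bundle defines a map ${\rm BL}:\Fl\to\Bun_G$, invariant under $G(\Qp)$ and under the $\tilde\tau$.

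Fix $\lambda\in\Lambda_\mu$. The point $x_\lambda$ gives a $T$-bundle over $\Spd C$. We choose an isomorphism of it with the pullback of a point $b:\Spd k\to\Bun_T$. Then $\tilde\tau$, for $\tau\in\cW_{E_\lambda}$, acts on this bundle through ${\rm Aut}(b)=T(\Qp)$. By Lubin-Tate theory it acts as $r_\lambda(\tau)$; see \cite[\S II.2, \S IX.6]{FS}. (That the signs agree with (\ref{special_eq}) is the case of tori in Theorem \ref{igusa_thm} below.) Thus
$$
\theta_\tau=r_\lambda(\tau)^{-1}\,\tilde\tau
$$
acts trivially on $b$.

Let $U'\subset G_{\Qp}$ be a unipotent subgroup normalized by $T$. Put
$$
\cB(U')=\Bun_{U'T}\times_{\Bun_T,\,b}\Spd k .
$$

\begin{lemma}\label{fibration_lem}
Modification of the trivial $U'T$-bundle defines a map
$$
q:[U'x_\lambda/U'(\Qp)]\longrightarrow\cB(U')\times\Spd C
$$
which intertwines $\theta_\tau$ with $1\times\tilde\tau$. Locally in the v-topology, $q$ is a product with an affine space. Its relative dimension is the number of roots $\alpha$ of $U'$ with $\langle\alpha,\lambda\rangle=1$.
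\end{lemma}

\begin{proof}
Consider the stack over $\Spd C$ of modifications $\cE_0\dashrightarrow\cE$ of $U'T$-bundles at the given untilt, in the relative position $\lambda(\xi)^{-1}$, together with a trivialization of the $T$-bundle of $\cE_0$. The sheaf $\mathcal O$ on the relative curve has cohomology $\underline{\Qp}$, in degree $0$ \cite[Prop.\,II.2.5]{FS}. By d\'evissage, $\cE_0$ is therefore locally trivial, with automorphism group $U'(\Qp)$. Since $\lambda$ is minuscule, the modifications of a trivialized $\cE_0$ form the space $U'/(U'\cap P_\lambda)$. So our stack is $[U'x_\lambda/U'(\Qp)]$.

The map $q$ remembers $\cE$, whose $T$-bundle is identified with $b$. Once $\cE$ is trivialized over $B^+_{\rm dR}$, the possible $\cE_0$ form the affine space $U'/(U'\cap P_{-\lambda})$. Equivariance holds because $\theta_\tau$ respects the identification with $b$.
\end{proof}

\begin{defn}
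We say that $\lambda$ {\em descends} if there are a subgroup $U'\subset U$ as above with $U'x_\lambda=C_\lambda$, a small v-stack $\mathcal Y$ over $\cB(U')$, and an isomorphism
$$
[\HT^{-1}(C_\lambda)/U'(\Qp)]\cong\mathcal Y\times_{\cB(U')}[C_\lambda/U'(\Qp)]
$$
over $[C_\lambda/U'(\Qp)]$, under which every $\theta_\tau$ acts as $1\times\theta_\tau$.
\end{defn}

\begin{prop}\label{scalar_prop}
If $\lambda$ descends, then $\tau\in\cW_{E_\lambda}$ acts on $M^i(C_\lambda)$ as $\|\tau\|^{n_\lambda}\,r_\lambda(\tau)$.
\end{prop}

\begin{proof}
Put $R=\Z/\ell^m$ and $n=n_\lambda$. The map $\mathcal Y\to\cB(U')$ is quasi-compact and quasi-separated, since v-locally it is a base change of $\HT$. Let $\mathcal F$ be the derived direct image of $R$ under it. By base change \cite[Prop.\,17.6]{S17}, the derived direct image $\mathcal G$ of $R$ under $\HT$, on $[C_\lambda/U'(\Qp)]$, is the pullback of $\mathcal F$, compatibly with $\theta_\tau$.

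Pullback along $q$ is fully faithful by Lemma \ref{fibration_lem}. So is pullback along $\Spd C\to\Spd k$ \cite[Thm.\,19.5]{S17}. Hence
$$
{\rm Ext}^{2n-i}_{[C_\lambda/U'(\Qp)]}(\mathcal G,R)={\rm Ext}^{2n-i}_{\cB(U')}(\mathcal F,R),
$$
and $\theta_\tau$ acts trivially on this group. The ring $R$ is self-injective and $U'(\Qp)$-coinvariants are exact. So Poincar\'e duality on $C_\lambda$ identifies the same group with
$$
{\rm Hom}\big(H^i_c(\HT^{-1}C_\lambda,R)_{U'(\Qp)},\,R(-n)\big).
$$
Therefore $r_\lambda(\tau)^{-1}\tau$ acts by $\|\tau\|^n$ on the $U'(\Qp)$-coinvariants. It then does so on their quotient, the $U(\Qp)$-coinvariants.
\end{proof}

\begin{cor}\label{trace_cor}
If $\|\tau\|\geq1$ and every $\lambda$ fixed by $\tau$ descends, then \textup{(\ref{A_eq})} holds for all $\phi$ and all $f^p$ of level $K^p$.
\end{cor}

\begin{proof}
Take $T_0$ so small that $\phi$ is $T_0$-invariant. Suppose first that $\ell$ lies outside the finite set of Corollary \ref{A1_cor}. The union of the cells of dimension $\geq n$ is open and $\cW_v$-stable. Filtering by these sets gives $M^*(\Fl)=\bigoplus_\lambda M^*(C_\lambda)$ as virtual modules with $\cW_v$-action. The element $\tau$ permutes the summands, so only those with $\tau\lambda=\lambda$ contribute to the trace. By Proposition \ref{scalar_prop} and (\ref{dim_eq}), $\tau$ acts on $\delta^{-1/2}\otimes M^i(C_\lambda)$ as $\|\tau\|^{d/2}r_\lambda(\tau)$. Corollary \ref{A1_cor} now gives (\ref{A_eq}).

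On a smooth proper variety over $E_v$, the alternating trace of $\tau$ composed with an algebraic correspondence is rational and independent of $\ell\neq p$ \cite[Thm.\,0.1]{Sai}. So (\ref{A_eq}) holds for every $\ell\ne p$ when $\phi=\phi_t$ with $t\in T_\epsilon$. Both sides are finite linear combinations of characters of $t$, so it holds for all $t$.
\end{proof}

\subsection{Proof of Theorem \ref{thm_A} in case (a)}

We use the following result of Daniels, van Hoften, Kim and Zhang \cite[\S1.2]{DHKZ}. The last clause is one of the axioms of \cite[Def.\,5.4]{Kim}, which they verify.

\begin{theorem}\label{igusa_thm}
Let $(G,X)$ be of abelian type, and let $p$ be any prime. There is a small v-stack ${\rm Igs}$ over the $\mathbb F_p$-stack $\Bun_G$, and a $G(\Qp)$-equivariant isomorphism
$$
\varprojlim_{K_p}\Sh_{K^pK_p,E_v}\cong{\rm Igs}\times_{\Bun_G}\Fl_{E_v}
$$
under which $\HT$ is the second projection. The automorphism $\Fr\times1$ of the fiber product, defined using the canonical isomorphism $\Fr\cong{\rm id}$ on $\Bun_G$, is the identity.
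\end{theorem}

By the last clause, $\tilde\tau$ acts on $\cX={\rm Igs}_k\times_{\Bun_G}\Fl$ through the second factor alone. The restriction of ${\rm BL}$ to $[C_\lambda/U(\Qp)]$ factors through $\cB(U)$. So every $\lambda$ descends, with $U'=U$ and $\mathcal Y={\rm Igs}_k\times_{\Bun_G}\cB(U)$. Apply Corollary \ref{trace_cor}. \qed

\begin{Remark}
In this case Proposition \ref{scalar_prop} is a form of the compatibility of Hecke operators with constant terms, as in \cite{BG,Ham}. Congruence relations, such as those of \cite{DHKZ}, restrict the eigenvalues of $\tau$. Their multiplicities come from Proposition \ref{lef_prop}.
\end{Remark}

\section{The $\mu$-ordinary cells of an arbitrary Shimura variety}\label{ord_sec}

By Corollary \ref{trace_cor}, the next theorem implies Theorem \ref{thm_A} in case (b).

\begin{theorem}\label{ord_thm}
Fix $(G,X)$ and a sufficiently small $K$. For all but finitely many $p$, every $\lambda\in W_0\mu$ descends at level $K^p$.
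\end{theorem}

\subsection{The $\mu$-ordinary locus}

We discard finitely many $p$. Then $E_v/\Qp$ is unramified, with ring of integers $\mathcal O_v$ and residue field $\mathbb F_q$, and $K=K^pK_p$ with $K_p$ hyperspecial. We take $B$ and $T$ over $\Zp$. The variety $\Sh_K$ spreads out to a smooth projective $\mathcal O_v$-scheme $\cS$ with ample canonical bundle.

For large $p$, this is a limpid integral canonical model in the sense of \cite{MY}; compare \cite{BST}. We need the following properties from \cite[\S\S1.1--1.4]{MY}. The formal completion of $\cS$ has a formally \'etale map to the stack of apertures, which induces the $p$-adic local system on $\Sh_K$. The special fiber maps smoothly to the stack of $G$-zips. The preimage $Y$ of the open stratum is the $\mu$-ordinary locus, and
\begin{enumerate}
\item[(i)] every point of $Y(k)$ lifts to a special point in $\cS(W(k))$.
\end{enumerate}
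Fix $\lambda\in W_0\mu$, so that $E_\lambda=E_v$. There are two further standard consequences.
\begin{enumerate}
\item[(ii)] $Y$ is the nonvanishing locus of a section ${\rm Ha}$ of an ample line bundle. In particular it is affine.
\item[(iii)] A rank one point $x$ of $\cX$ reduces into $Y$ if and only if $\HT(x)\in G(\Qp)x_\lambda=K_px_\lambda$.
\end{enumerate}
For (ii), formal \'etaleness identifies the canonical bundle with an automorphic line bundle, and a power of this bundle has a $\mu$-ordinary Hasse invariant \cite{KW}. For (iii), the aperture at $x$ shows that ${\rm BL}(\HT(x))$ is the bundle attached to the isocrystal of the reduction. The set $Y$ is the $\mu$-ordinary Newton stratum \cite{Wor}. The corresponding Newton stratum of $\Fl$ (see \cite{CS}) is $G(\Qp)x_\lambda$, by the Hodge-Newton decomposition.

Let $\nu$ be the sum of the ${\rm Gal}(E_v/\Qp)$-conjugates of $\lambda$. These conjugates lie in one closed chamber. So $P=P_\nu=LN$ is the intersection of the Galois conjugates of $P_\lambda$, the cocharacter $\lambda$ is central in $L$, and the opposite radical $N^-$ contains $N_\lambda^-$. Every root $\alpha$ of $N^-$ has $\langle\alpha,\lambda\rangle\leq0$.

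Put $a=\nu(p)$. It equals $r_\lambda(\sigma)$ for some arithmetic Frobenius element $\sigma\in\cW_v$. Conjugation by $a$ contracts $N$, and $a^{-1}$ contracts $\cU_\lambda$ to $x_\lambda$. The weights of $\nu$ on ${\rm Lie}\,N$ lie between $1$ and $[E:\Q]$, and we assume $p-1>[E:\Q]$.

For $m\geq1$, let $\Omega_m\subset\cU_\lambda$ be the ball of points congruent to $x_\lambda$ modulo $p^m$. Its $K_p$-translates are equal or disjoint. Its stabilizer $K_m=N(\Zp)L(\Zp)N_m^-$ is the preimage of $P(\Z/p^m)$ in $K_p$. So $S_m=\HT^{-1}(\Omega_m)/K_m$ is an open subspace of $\Sh_K$, defined over $E_v$.

Let $\mathfrak Y$ be the open formal subscheme of $\widehat\cS$ with special fiber $Y$. By (iii) and quasi-compactness, the $S_m$ and the sets $S(\eta)=\{|{\rm Ha}|\geq|p|^\eta\}$, for $0<\eta<1$, are mutually cofinal systems of neighborhoods of $\mathfrak Y^{\rm rig}$. Fix $m$ with $aK_ma^{-1}\subset K_p$. Then $a$ induces a morphism over $E_v$
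$$
\sF:S_m\longrightarrow\Sh_K .
$$

\begin{lemma}\label{lift_lem}
The map $\sF$ induces an endomorphism of $\mathfrak Y$ lifting the $q$-Frobenius $\Fr_Y$ of $Y$. Every point of $Y(k)$ is the reduction of a special point $x\in\cX$ with $\lambda_x=\lambda$.
\end{lemma}

\begin{proof}
By (iii), $\sF$ preserves $\mathfrak Y^{\rm rig}$. It extends to $\mathfrak Y$ because $\mathfrak Y$ is smooth and affine.

Lift a point of $Y(k)$ as in (i), and then to a special point $x\in\HT^{-1}(x_\lambda)$. The smallest $\Qp$-torus containing $\lambda_x$ lies in $P_{\lambda_x}=P_\lambda$. Hence it lies in $P$, and so in $uLu^{-1}$ for some $u\in N(\Qp)$. The cocharacters $u^{-1}\lambda_xu$ and $\lambda$ of $L$ are conjugate under $P_\lambda$, so they are equal. By (\ref{special_eq}), $\tau x=g_\tau x$ for $\tau\in\cW_v$, where $g_\tau=ur_\lambda(\tau)u^{-1}$.

Let $\tau$ lie in the inertia group. By (i), $\tau x\in K_px$, so $g_\tau\gamma\in K_p$ for some $\gamma$ in the stabilizer of $x$ in $G(\Qp)$. This stabilizer is discrete and torsion-free, and it commutes with $g_\tau$. Both $g_\tau$ and $g_\tau\gamma$ are compact elements, so $\gamma=1$. In particular $u\nu(\Zp^\times)u^{-1}\subset K_p$. If $z$ is a primitive root modulo $p$, then $\nu(z)-1$ is invertible on ${\rm Lie}\,N$ over $\Zp$. It follows that $u\in N(\Zp)$, and we may replace $x$ by $u^{-1}x$.

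Now $\lambda_x=\lambda$ and $ax=\sigma x$. So the reduction of $\sF$ agrees with $\Fr_Y$ on $Y(k)$, and hence on the reduced scheme $Y$.
\end{proof}

\subsection{Tilting the open chart}

Put
$$
D=\HT^{-1}(\cU_\lambda)/N^-(\Qp),\qquad D_0=D/L(\Zp).
$$
The group $N^-(\Qp)L(\Zp)$ is a union of compact subgroups, so $D\to D_0$ is an $L(\Zp)$-torsor. The $\theta_\tau$ commute with $L(\Zp)$. Let $Y^\diamondsuit$ be the v-sheaf over $\Spd k$ with $Y^\diamondsuit(R,R^+)=Y(R)$.

\begin{prop}\label{tilt_prop}
There is an isomorphism $D_0\cong Y^\diamondsuit\times\Spd C$ under which $\theta_\tau$ acts as $1\times\tilde\tau$.
\end{prop}

\begin{proof}
We work v-locally, with points valued in perfectoid pairs $(R,R^+)$ over $C$. Choose $m'\geq m$ with $a\Omega_{m'}\subset\Omega_m$. A {\em backward orbit} is a sequence $(x_n)_{n\gg0}$ in $S_{m'}$ with $\sF(x_{n+1})=x_n$. Two sequences which agree for large $n$ are identified.

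{\em Step 1: the map $x\mapsto(K_pa^{-n}x)_n$ identifies $D_0$ with the sheaf of backward orbits.} It is well defined, since $a^{-n}ga^n\in K_p$ for $g\in N^-(\Qp)L(\Zp)$ and large $n$.

Suppose $a^{-n}x'=k_na^{-n}x$ with $k_n\in K_p$ for all large $n$. Then $k_n\in K_m$ for large $n$, and $k_n=ak_{n+1}a^{-1}$ because $K_p$ acts freely. So $x'=gx$, where $a^{-n}ga^n\in K_m$ for all large $n$. This forces $g\in N^-(\Qp)L(\Zp)$, which proves injectivity.

Given a backward orbit, lift $x_n$ to $\tilde x_n\in\HT^{-1}(\Omega_{m'})$. Then $a\tilde x_{n+1}=k_n\tilde x_n$ with $k_n\in K_m$. We construct $l_n\in K_m$ with $al_{n+1}a^{-1}k_n=l_n$. Suppose they have been found up to the index $n$. For $u\in N(\Zp)$, multiplying each $l_{n-i}$ on the left by $a^iua^{-i}$ preserves the equations. We can thereby arrange that $l_nk_n^{-1}\in L(\Zp)N^-_m$, and then put $l_{n+1}=a^{-1}l_nk_n^{-1}a$. The successive corrections converge. The point $a^nl_n\tilde x_n$ is independent of $n$ and maps to the given orbit.

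{\em Step 2: backward orbits are points of $Y(R^\flat)$.} Embed $\cS$ in projective space. The distance from $\sF(x)$ to the point with the $q$-th powers of the coordinates of $x$ is continuous on the Berkovich space. It is at most $|p|$ on $\mathfrak Y^{\rm rig}$, by Lemma \ref{lift_lem}. So it is less than $|p|^{1/2}$ on $S(\eta)\subset S_{m'}$ for some $\eta<1/4$.

As $\cS$ is smooth, $S(\eta)$ is a union of polydiscs of radius $|p|^{1/4}$. On each of them, $\sF$ is the $q$-th power map plus a function bounded by $|p|^{1/2}$. Hence, on $S(\eta)$ and for $c\geq1/4$,
\begin{equation}\label{contract_eq}
x\equiv x'\bmod p^c\quad\Longrightarrow\quad\sF(x)\equiv\sF(x')\bmod p^{c+1/4}.
\end{equation}

By Step 1 a backward orbit eventually lies in $S(\eta)$. Its reduction is then a point
$$
y\in\varprojlim_{x\mapsto x^q}\cS(R^+/p^{1/4})=\cS(R^{\flat+}).
$$
We have $|{\rm Ha}(y)|=|{\rm Ha}(x_n)|^{q^n}\neq0$, so $y\in Y(R^\flat)$. Conversely, a point $y\in Y(R^\flat)$ extends locally to $\cS(R^{\flat+})$. Lift the reduction of $y^{1/q^n}$ to $x'_n\in\cS(R^+)$. For large $n$ it lies in $S(\eta)$. By (\ref{contract_eq}), the limits $x_n=\lim_i\sF^i(x'_{n+i})$ exist and form the unique backward orbit which reduces to $y$.

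{\em Step 3: equivariance.} The isomorphism we have constructed is defined over $E_v$. The element $a$ shifts backward orbits, so it acts as $\Fr_Y\times1$. If $\tau$ induces the $n$-th power of $\sigma$ on $k$, then $r_\lambda(\tau)\in a^nL(\Zp)$ and $\tilde\tau$ acts as $\Fr_Y^n\times\tilde\tau$. So $\theta_\tau$ acts as $1\times\tilde\tau$.
\end{proof}

\begin{Remark}
Step 2 follows Scholze's treatment of the anticanonical tower \cite{S15}. A Frobenius lift on the $\mu$-ordinary locus also appears in \cite{MY}, and Partofard \cite{Par} uses it to prove that $\cX$ is perfectoid.
\end{Remark}

\subsection{Proof of Theorem \ref{ord_thm}}

It remains to show that the torsor $D$ and its period map are constant along $\Spd C$. We use Drinfeld's lemma (\cite[\S16.3]{SW}, \cite[\S IV.7]{FS}): for a small v-sheaf $Z$ over $k$, finite \'etale covers of $Z\times{\rm Div}^1$ are equivalent to finite \'etale covers of $Z$ with a continuous action of $\cW_v$.

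\begin{lemma}\label{torsor_lem}
There is an $L(\Zp)$-torsor $\widetilde Y\to Y^\diamondsuit$ with $D\cong\widetilde Y\times\Spd C$, such that $\theta_\tau$ acts as $1\times\tilde\tau$.
\end{lemma}

\begin{proof}
By Proposition \ref{tilt_prop}, the $\theta_\tau$ descend $D$ to $Y^\diamondsuit\times{\rm Div}^1$. By Drinfeld's lemma $D=\widetilde Y\times\Spd C$, where $\cW_v$ acts on $\widetilde Y$ by automorphisms of the torsor. To see that this action is trivial, it suffices to find a fixed point over each connected component of $Y_k$.

Let $y\in Y(k)$, and let $x$ be a special point above it as in Lemma \ref{lift_lem}. By (\ref{special_eq}), the section $x:\Spd C\to D$ intertwines $\tilde\tau$ and $\theta_\tau$. Its backward orbit is $(K_p\sigma^{-n}x)_n$, which lies in $\cS(W(k))$. So its image in $Y^\diamondsuit$ is the constant point $y$. It therefore defines a fixed point in the fiber of $\widetilde Y$ over $y$.
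\end{proof}

Put $\cB=\cB(N^-)$. This is the chart $\widetilde{\mathcal M}_b$ of \cite[\S V.3]{FS}, a separated v-sheaf. By Lemma \ref{fibration_lem},
\begin{equation}\label{chart_eq}
\cU_\lambda/N^-(\Qp)\cong\cB\times\Spd C .
\end{equation}
So $\HT$ induces a $\cW_v$-invariant map $D\to\cB$, that is, a map $\beta:\widetilde Y\times{\rm Div}^1\to\cB$.

\begin{lemma}\label{constant_lem}
The map $\beta$ factors through $\widetilde Y$.
\end{lemma}

\begin{proof}
Since $\cB$ is separated, it suffices to check this over each geometric point of $\widetilde Y$. After enlarging its field, we may take the point to be $\Spd C'$ for a complete algebraically closed extension $C'$ of $C$. Now base change (\ref{chart_eq}) along $\Spd C'\to\Spd C$. We must show that any map over $\Spd C'$
$$
{\rm Div}^1\times\Spd C'\longrightarrow\cU_{\lambda,C'}/N^-(\Qp)
$$
is constant.

Such a map defines an $N^-(\Qp)$-torsor on its source. The source is quasi-compact and quasi-separated, and $N^-(\Qp)$ is a union of compact open subgroups. So the torsor reduces to one of these subgroups. By Drinfeld's lemma, it becomes trivial on the ${\rm Gal}(\overline\Q_p/E_v)$-cover
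$$
(\Spd C/\Fr_q^{\Z})\times_{\Spd\mathbb F_q}\Spd C' ,
$$
where $\Fr_q$ is the absolute $q$-Frobenius. On this cover the map lifts to the affine space $\cU_{\lambda,C'}$.

The cover is the base change to $C'$ of the Fargues-Fontaine curve of $(C^\flat,E_v)$. That curve has ring of global functions $E_v$. Expanding in a Banach basis of $C'$ over $E_v$ shows that its base change has ring of global functions $C'$. So the lift is constant.
\end{proof}

Thus $D=\widetilde Y\times_{\cB}(\cU_\lambda/N^-(\Qp))$, with $\theta_\tau$ acting trivially on $\widetilde Y$. The group $U'=U\cap N^-$ contains $U\cap N_\lambda^-$, so it is transitive on $C_\lambda$. Pulling back along $[C_\lambda/U'(\Qp)]\to\cU_\lambda/N^-(\Qp)$ shows that $\lambda$ descends, with $\mathcal Y=\widetilde Y\times_\cB\cB(U')$. This proves Theorem \ref{ord_thm}, and with it Theorem \ref{thm_A}. \qed

\section{Stabilization}\label{stab_sec}

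From now on we assume $(*)$.

\subsection{The representations $\Pi_H$}

We follow \cite{LS,KS}. We consider the elliptic endoscopic data $(H,\mathcal H,s,\eta)$ of $G$ for which the elliptic maximal torus of $G_\R$ transfers to $H_\R$. For all other data we put $\Pi_H=0$. If $\mathcal H$ is not an $L$-group, we replace $H$ by a $z$-extension as in \cite[\S2.2]{KS}, and all functions and representations have the prescribed central character. We suppress this from the notation. The auxiliary $L$-embeddings are chosen unitary. Parameters for $H$ then take values in $\mathcal H\subset{}^LG$.

Transfer factors are normalized to satisfy the product formula, and at $p$ by a splitting with Borel pair $(B,T)$. We use ordinary endoscopic transfer and the ordinary fundamental lemma, which are theorems of Ng\^o, Waldspurger and Hales.

Kottwitz constructs a linear combination $f^H_\infty$ of Euler-Poincar\'e functions on $H(\R)$ with the following property (\cite[\S7]{K90}; see also \cite[\S3.3]{SS} and \cite[\S8]{KSZ}). Its stable orbital integrals vanish on non-elliptic elements. If $\gamma_H$ matches a strongly regular $\gamma\in G(\R)$ which fixes $h\in X$, then
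\begin{equation}\label{infty_eq}
SO_{\gamma_H}(f_\infty^H)=\mu_h(s)^{-1}\,\Delta_\infty(\gamma_H,\gamma)\,c(\gamma)^{-1},\qquad c(\gamma)=\vol\big(A_G(\R)^\circ\backslash G_\gamma(\R)\big).
\end{equation}
Here $\mu_h$ is paired with $s$ through $H_{\gamma_H}\cong G_\gamma$. Let $ST^H_e$ be the elliptic part of the stable trace formula of $H$.

\begin{lemma}\label{spectral_lem}
The stable distribution $f\mapsto ST_e^H(ff^H_\infty)$ on $H(\A_f)$ is the character of an admissible virtual representation $\Pi_H=\sum a_H(\pi)\,\pi$ with complex coefficients.
\end{lemma}

\begin{proof}
This is a standard argument. We prove it for any combination $f_\infty$ of Euler-Poincar\'e functions, by induction on $\dim H_{\rm ad}$. Condition $(*)$ passes to endoscopic groups. It implies that for every proper Levi subgroup $M\subset H$, the center of $M/Z(H)$ has larger split rank over $\R$ than over $\Q$. So no such $M$ is cuspidal. Arthur's formula (\cite[Thm.\,6.1]{A89}; see \cite{Dal} for central characters) then says that the trace of $ff_\infty$ on the discrete spectrum equals the elliptic part $T_e^H(ff_\infty)$ of the trace formula.

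By \cite{K86,L04}, we have $ST_e^H=T_e^H-\sum_{H'\neq H}\iota(H,H')\,ST_e^{H'}$. The transfers of $f_\infty$ are again combinations of Euler-Poincar\'e functions. The transfer of a stable virtual character is a virtual character, by \cite{A96} and the fundamental lemma. The induction hypothesis finishes the proof.
\end{proof}

\subsection{Transfer at $p$}\label{transfer_sec}

Fix a Borel pair $(B_H,T_H)$ of $H$ over $\Qp$, with modulus $\delta_H$. Let $J_H$ be the set of admissible isomorphisms $j:T_H\to T$ over $\Qp$ which take positive roots of $H$ to positive roots of $G$. It may be empty. The stable classes in $H(\Qp)$ matching a contracting element $t$ are those of the $j^{-1}(t)$, for $j\in J_H$. They are distinct. Each of them, like the stable class of $t$, is a single conjugacy class.

Each $j$ determines a $\widehat G$-conjugate of the endoscopic datum which carries ${}^LT_H$ onto ${}^LT$. It carries $s$ to an element $s_j\in\widehat T$. It carries the parameter of a character $\chi$ of $T_H(\Qp)$ to that of a character $\chi_j$ of $T(\Qp)$. The unitary character $\omega_j=(\chi_j\circ j)/\chi$ does not depend on $\chi$. For $\phi\in C_c^\infty(T(\Qp))$ put
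$$
\phi_j=\omega_j\cdot(\phi\circ j),\qquad\phi^H=\sum_{j\in J_H}\phi_j .
$$
Thus $\chi(\phi_j)=\chi_j(\phi)$.

If $\phi$ is supported on contracting elements, choose $f_\phi\in C_c^\infty(G(\Qp))$, supported on their conjugates, with $O_t(f_\phi)=\delta^{1/2}(t)\phi(t)$ for all contracting $t$. By the Weyl integration formula and Casselman's theorem \cite{Cas}, every admissible $\pi$ satisfies
\begin{equation}\label{cas_eq}
\tr\pi(f_\phi)=\tr(\phi\,|\,\Jac\pi).
\end{equation}
We use the same notation on $H$.

\begin{lemma}\label{transfer_lem}
\textup{(1)} The function $\sum_{j\in J_H}f_{\phi_j}$ is a transfer of $f_\phi$.

\textup{(2)} For $j\in J_H$ and $\tau\in\cW_v$,
$$
\tr\big(s\,\psi_\chi(\tau)\,\big|\,V_\mu\big)=\sum_{\tau\lambda=\lambda}\lambda(s_j)\,\chi_j(r_\lambda(\tau)).
$$
\end{lemma}

\begin{proof}
(1) The Galois group preserves the positive roots of $T$, so all roots are asymmetric. In the definition of $\Delta_p$ in \cite{LS} we may take trivial $\chi$-data, and $a$-data equal to $1$ on the positive roots. Then $\Delta_I=\Delta_{II}=\Delta_{III_1}=1$ and $\Delta_{III_2}=\omega_j$. So for $jy$ contracting,
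$$
\Delta_p(y,jy)=\omega_j(y)\,\delta_H^{1/2}(y)\,\delta^{-1/2}(jy).
$$
This gives $\Delta_p(y,jy)\,O_{jy}(f_\phi)=O_y(f_{\phi_j})$, as required.

(2) The element $s_j\psi_{\chi_j}(\tau)$ permutes the weight lines of $V_\mu$ as $\tau$ permutes $\Lambda_\mu$. If $\tau\lambda=\lambda$, then $\lambda=w\mu$ for a $\tau$-fixed element $w$ of the absolute Weyl group. The Tits lift of $w$ is $\tau$-fixed. So $1\rtimes\tau$ acts trivially on the line of weight $\lambda$, as it does on the highest weight line. By functoriality of the Langlands correspondence for tori, $\psi_{\chi_j}(\tau)$ then acts on this line by $\chi_j(r_\lambda(\tau))$.
\end{proof}

\subsection{Proof of Theorem \ref{thm_B}}

\begin{prop}\label{stab_prop}
For all $\lambda$, $\phi$ and $f^p$,
$$
\tr(\phi\times f^p\,|\,A_\lambda)=\sum_H\iota(G,H)\sum_{j\in J_H}\lambda(s_j)\,\tr\big(\phi_j\times f^{p,H}\,\big|\,\Jac\Pi_H\big).
$$
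\end{prop}

\begin{proof}
Only finitely many $H$ contribute. At a given level both sides are finite sums of characters in $\phi$. So we may assume that $\phi$ is supported on $T_\epsilon$ with $\epsilon$ small, and the left side is $N_\lambda(\phi,f^p)$.

Fix a rational stable class $\mathfrak o$, in the quasi-split inner form of $G$, which is elliptic over $\R$ and contains a contracting element over $\Qp$. Let $S$ be its centralizer torus. The contracting element identifies $S_{\Qp}$ with $T$, so $\lambda$ becomes a cocharacter $\lambda_{\mathfrak o}$ of $S$.

Up to $G(\R)$-conjugacy there is exactly one pair $(\gamma_\infty,h)$ with $\gamma_\infty\in G(\R)$ in $\mathfrak o$, $\gamma_\infty h=h$ and $\mu_h=\lambda_{\mathfrak o}$. To see this, conjugate $h$ to a fixed $h_0$, and $\gamma_\infty$ into a fixed maximal torus of the centralizer of $h_0$. The absolute Weyl group of this torus acts on it over $\R$. So $\gamma_\infty$ exists, and it is unique up to the stabilizer of $\mu_{h_0}$ in the Weyl group. That stabilizer is realized in the centralizer of $h_0$ in $G(\R)$.

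Hence the special pairs of type $\lambda$ in $\mathfrak o$ correspond to the rational elements $\gamma\in\mathfrak o$ which are $G(\R)$-conjugate to $\gamma_\infty$. Moreover $\vol(S(\Q)\backslash S(\A_f))$ is the Tamagawa number of $S$ divided by $c(\gamma_\infty)$. Choose a function $f_\infty$ on $G(\R)$ with orbital integral $c(\gamma_\infty)^{-1}$ at $\gamma_\infty$, and $0$ at the other real classes in $\mathfrak o$. Then the contribution of $\mathfrak o$ to $N_\lambda(\phi,f^p)$ is its contribution to $T^G_e(f^pf_\phi f_\infty)$.

The stabilization of the strongly regular elliptic terms \cite[\S6.4]{KS} is carried out one stable class at a time. It expresses this contribution as
$$
\sum_H\iota(G,H)\,{\rm Tam}(H)\sum_{\gamma_H\mapsto\mathfrak o}SO_{\gamma_H}(f^{p,H}f_\phi^H)\;\Delta_\infty(\gamma_H,\gamma_\infty)\,c(\gamma_\infty)^{-1},
$$
where ${\rm Tam}(H)$ is the Tamagawa number. By (\ref{infty_eq}), the product of the last two factors is $\lambda_{\mathfrak o}(s)\,SO_{\gamma_H}(f^H_\infty)$. At $p$ the class $\gamma_H$ belongs to a unique $j\in J_H$, and then $\lambda_{\mathfrak o}(s)=\lambda(s_j)$. Summing over $\mathfrak o$ and using Lemma \ref{transfer_lem}(1), we find
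$$
N_\lambda(\phi,f^p)=\sum_H\iota(G,H)\sum_{j\in J_H}\lambda(s_j)\,ST_e^H\big(f^{p,H}f_{\phi_j}f^H_\infty\big).
$$
There are no other terms in $ST^H_e$, by the support properties of $f_{\phi_j}$ and $f^H_\infty$. Now apply Lemma \ref{spectral_lem} and (\ref{cas_eq}).
\end{proof}

Insert Proposition \ref{stab_prop} into (\ref{A_eq}). Fix $H$, $\pi$, $j$, and a character $\chi$ occurring in $\Jac\pi_p$. Apart from the factor $\|\tau\|^{d/2}\iota(G,H)\,a_H(\pi)\tr\pi^p(f^{p,H})$, their contribution is
$$
\sum_{\tau\lambda=\lambda}\lambda(s_j)\,\chi_j(r_\lambda(\tau))\,\chi_j(\phi)=\chi(\phi_j)\,\tr\big(s\,\psi_\chi(\tau)\,\big|\,V_\mu\big),
$$
by Lemma \ref{transfer_lem}(2). The parameter $\psi_\chi$ is $\widehat H$-conjugate to $\psi_{\pi_p}$. Summing over $j$ and $\chi$ gives Theorem \ref{thm_B}. \qed

\section{On zeta functions}\label{zeta_sec}

\subsection{Proof of Theorem \ref{thm_C}}

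For both choices of $K_p$ and every admissible $\pi$, the projection $\pi^{K_p}\to(\Jac\pi)^{K_p\cap T}$ is bijective \cite[Prop.\,6.7]{MP}. Apply Theorem \ref{thm_B} with $\phi=e_{K_p\cap T}$ and $f^p=e_{K^p}$. For all $\tau$ with $\|\tau\|\geq1$ we get
$$
\tr\big(\tau\,\big|\,H^*(\Sh_{K,\bar E},\Ql)\big)=\|\tau\|^{d/2}\sum_{H,\,\pi,\,z}z\,n_H(\pi)\,\tr\big(\psi_{\pi_p}(\tau)\,\big|\,V_z\big).
$$
The $V_z$ are stable under $\cW_v$, since $s$ is Galois-invariant at $p$ up to an element of $Z(\widehat G)$, which acts on $V_\mu$ by a scalar.

Average over the lifts $\tau$ of the $r$-th power of geometric Frobenius. On the left this gives the semisimple trace, and on the right the traces on the inertia invariants. These are the coefficients of the logarithms of the two sides in Theorem \ref{thm_C}. \qed

\subsection{Spherical representations and Jacquet modules}

Let $G'$ be an unramified group over $\Qp$, with a hyperspecial subgroup and a Borel pair. For an unramified character $\chi$, let $i(\chi)$ be the normalized principal series and $\pi_\chi$ its spherical constituent. Call $\chi$ {\em antidominant} if $|\chi(\alpha^\vee(p))|\geq1$ for every positive relative coroot $\alpha^\vee$.

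\begin{lemma}\label{spherical_lem}
Let $\Theta$ be an admissible virtual representation of $G'(\Qp)$ which is invariant under $G'_{\rm ad}(\Qp)$. Let $\Theta^\sharp=\sum m_\chi\,i(\chi)$, where $\chi$ runs over the Weyl orbits of unramified characters and $m_\chi$ is the coefficient of $\pi_\chi$ in $\Theta$. Then every antidominant unramified character has the same multiplicity in $\Jac\Theta$ and in $\Jac\Theta^\sharp$.
\end{lemma}

\begin{proof}
Let $\chi$ be antidominant, and let $M$ be the Levi subgroup centralizing $|\chi|$. By the Langlands classification, the irreducible representations whose Jacquet module contains $\chi$ are the Langlands subrepresentations attached to the constituents of the essentially unitary principal series $i^M(\chi)$. By Keys \cite{Key}, these constituents are permuted transitively by $M_{\rm ad}(\Qp)$. The group $(M/Z(G'))(\Qp)$ maps onto $M_{\rm ad}(\Qp)$, because the center of $M/Z(G')$ is an induced torus.

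So the representations in question are $G'_{\rm ad}(\Qp)$-conjugate, and one of them is $\pi_\chi$. Each of them therefore has coefficient $m_\chi$ in $\Theta$ and multiplicity one in $i(\chi)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm_D}}

The transfer of a spherical function to a ramified datum vanishes \cite[Prop.\,7.5]{K86}, and a datum with $J_H\neq\emptyset$ is unramified at $p$. So the data which contribute to Theorem \ref{thm_B} or to Theorem \ref{thm_D} lie in a finite set independent of $p$. We may assume that they, and all auxiliary choices, are unramified at $p$.

We claim that $J_H\neq\emptyset$ for all of them. Let $x\in\mathcal H$ be a semisimple element above Frobenius. After changing $s$ by a central element, $s$ commutes with $x$. Since $\widehat G$ is simply connected, the centralizer $\widehat G^x$ is connected, by Steinberg's theorem. So $s$ lies in a maximal torus of $\widehat G^x$, and this torus lies in $\widehat H^x$. Thus $\widehat G^x$ and $\widehat H^x$ have the same rank. These ranks are the split ranks over $\Qp$ of $G$ and of the endoscopic group (before any $z$-extension). Hence the transfer of $T_H$ to $G$ is conjugate to $T$, which proves the claim.

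The admissible isomorphisms $T_H\to T$ over $\Qp$ then form a $W_0$-torsor. The set $J_H$ represents its orbits under the relative Weyl group of $H$. Consequently
\begin{equation}\label{ps_eq}
\tr\big(\phi^H\,\big|\,\Jac i(\chi)\big)=\tr\big(\phi\,\big|\,\Jac i(\chi_j)\big)\qquad(j\in J_H).
\end{equation}

Let $\Theta$ be the virtual representation of $G(\Qp)$ with character $f_p\mapsto\tr(\tau\times f^pf_p\,|\,\bH^*)$, and put
$$
\Theta_H=\|\tau\|^{d/2}\,\iota(G,H)\sum_{\Jac\pi_p\neq0}a_H(\pi)\,\tr\pi^p(f^{p,H})\,\tr\big(s\,\psi_{\pi_p}(\tau)\,\big|\,V_\mu\big)\;\pi_p .
$$
Theorem \ref{thm_B} says that $\tr(\phi\,|\,\Jac\Theta)=\sum_H\tr(\phi^H\,|\,\Jac\Theta_H)$ for all $\phi$.

Lemma \ref{spherical_lem} applies to $\Theta$, since $G$ is adjoint. It applies to $\Theta_H$, since $\Pi_H$ is stable and $H_{\rm ad}(\Qp)$ preserves the parameters $\psi_{\pi_p}$. If $\chi_j$ is unramified and antidominant, then so is $\chi$. Comparing the multiplicities of antidominant characters, and using (\ref{ps_eq}), we conclude that $\Theta^\sharp$ is obtained from $\sum_H\Theta_H^\sharp$ by replacing each $i(\chi)$ with $i(\chi_j)$. Adding up the coefficients gives
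$$
\tr\Theta(e_{K_p})=\sum_H\tr\Theta_H(e_{K_{H,p}}),
$$
with $K_{H,p}$ hyperspecial in $H(\Qp)$. By the fundamental lemma $e_{K_{H,p}}$ is a transfer of $e_{K_p}$. So this is the first formula of Theorem \ref{thm_D}.

The formula applies to the Frobenius elements at almost all places of degree one, and these places have density one. By the theorems of Chebotarev and Brauer-Nesbitt, it determines the class of $H^*(\Sh_{K,\bar E},\Ql)$ as a virtual Galois and Hecke module. Purity separates the degrees.

Finally, let $G$ be of type $E_7$ with $d=27$. Then $G={\rm Res}_{F/\Q}G_0$, and $\mu$ is nontrivial on exactly one absolutely simple factor. For almost all $p$ the group $G_0$ is split at every place above $p$, so $W_0$ is transitive on the $56$ elements of $\Lambda_\mu$. Every $\tau$ is then ordinary. Applying the first formula to $f=e_K$ and to all powers of Frobenius gives the second. \qed

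\end{document}
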